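# Free orthogonal quantum group factors embed in $L(\mathbb F_2)$ and have finite positive 1-bounded entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all large $N$, we embed the II$_1$ factor $L^\infty(O_N^+)$ in $L(\mathbb F_2)$ and show that its 1-bounded entropy has order $N^2$. This gives the first von Neumann algebras whose 1-bounded entropy is finite and positive. It also gives nonamenable subfactors of $L(\mathbb F_2)$ that are not free group factors. The factors $L^\infty(O_N^+)$ fall into infinitely many isomorphism classes, and they have trivial fundamental group for large $N$.

## 1. Introduction

Let $v=(v_{ij})$ be the universal $N\times N$ unitary with self-adjoint entries. Let $A_N=L^\infty(O_N^+)=\mathcal L(\mathbb FO_N)$ be the von Neumann algebra generated by its entries under the Haar trace. For $N\ge3$ this is a nonamenable II$_1$ factor [VV]. Write $h$ for the 1-bounded entropy of Jung and Hayes [J1, H1], an invariant of tracial von Neumann algebras.

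The best previous results are the following.

- Brannan and Vergnioux [BV] proved that $h(A_N)<\infty$. Interpolated free group factors have $h=\infty$, so $A_N$ is not one of them.
- Every nonamenable subalgebra of a free group factor has $h>0$. This is the solution of the Peterson–Thom conjecture by Hayes, Belinschi–Capitaine and Bordenave–Collins; see [HJK2].
- Hayes, Jekel and Kunnawalkam Elayavalli proved that $h(M^t)=t^{-2}h(M)$ for II$_1$ factors [HJK1, Proposition 1.3]. They point out that it is unknown whether any algebra has $0<h<\infty$.

The recent isomorphism of the free group factors [O, Sh], which we do not use, shows that free entropy dimension is not an invariant. This makes it more pressing to know whether $h$ carries numerical information. To my knowledge, no two of the factors $A_N$ had been distinguished. The folklore Nielsen–Schreier question was also open: is every nonamenable subfactor of a free group factor an interpolated free group factor?

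**Theorem.** There are absolute constants $N_0,c,C>0$ such that, for every $N\geq N_0$:

**(A)** $A_N$ is isomorphic to a subfactor of $L(\mathbb F_2)$;

**(B)** $cN^2\le h(A_N)\le CN^2$.

**Corollary.**

1. Every number in $(0,\infty)$ is the 1-bounded entropy of a subfactor of $L(\mathbb F_2)$.
2. $L(\mathbb F_2)$ has continuum many pairwise non-isomorphic nonamenable subfactors, none of which is an interpolated free group factor.
3. For $N\ge N_0$, the fundamental group of $A_N$ is trivial, and $A_N\cong A_{N'}$ for only finitely many $N'$.

*Proof.* We have $A_N^t\subset L(\mathbb F_\infty)^t\cong L(\mathbb F_\infty)\subset L(\mathbb F_2)$ by (A) and [R]. Now use (B) and the amplification formula. ∎

We do not compute $N_0$, and we do not distinguish $A_N$ from $A_{N+1}$.

**Method.** We solve $x^*x=1$, $x_{ij}=x_{ij}^*$ inside $L(\mathbb F_\infty)$. The solution is equivariant for an action of $O_N^+$, which forces it to have the Haar distribution.

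We reach it by free diffusions in directions $y$ with $x^*y+y^*x\approx0$. These directions are approximate eigenvectors of the edge-reversing operator of [V, BV]. We choose them so that the Itô term $y^*y$ cancels the error $x^*x-1$. An error $\varepsilon$ is halved in time $\varepsilon^{1/8}$, so the process converges.

The scheme is inspired by Nash's iteration and by Hessian descent for random polynomial systems [MS]. The splitting into four components in Section 5 is modelled on [V].

## 2. Preliminaries

### 2.1 Conventions

The constants $C$ and those in $O(\cdot)$ and $\asymp$ are absolute. In particular they do not depend on $N$. Throughout, $N$ is large and $\varepsilon$ is small. Errors are in operator norm unless stated otherwise.

For $x\in M_N(M)$ put $x^t=(x_{ji})$, $\bar x=(x_{ij}^*)$, $\operatorname{Tr}x=\sum x_{ii}\in M$ and $\operatorname{tr}=\operatorname{Tr}/N$. Call $x$ *real* if $\bar x=x$. The symbols $\tau$ and $\|\cdot\|_2$ refer to normalized traces. For operators on the spaces $V_n$ below, $\tau$ acts on the coefficients in $M$.

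### 2.2 Temperley–Lieb calculus

Write $N=q+q^{-1}$ with $q<1$, and $[n]=(q^{-n}-q^n)/(q^{-1}-q)$. Then $[i]/[j]\le q^{j-i}$ for $i\le j$. The map $\cup_i$ inserts $\sum_ke_k\otimes e_k$ in tensor positions $i,i+1$. It has norm $\sqrt N$, and its adjoint is $\cap_i$.

The Jones–Wenzl projection $p_n$ projects onto the joint kernel $V_n\subset(\mathbb C^N)^{\otimes n}$ of the $\cap_i$. Its rank is $d_n=[n+1]\asymp q^{-n}$. We use the following formula [FK, VV], together with its adjoint and their mirror images:
$$p_n=(p_{n-1}\otimes1)\Big(1+\sum_{i=1}^{n-1}(-1)^{n-i}\frac{[i]}{[n]}\cup_{n-1}\cap_i\Big).\tag{2.1}$$

Put $t_i\xi=p_{n+1}(e_i\otimes\xi)$ for $\xi\in V_n$, and $q_n=d_{n-1}/d_n$, which increases to $q$. Wenzl's recursion gives the following relations on $V_n$ for $n\ge1$ (compare [HN]):
$$\sum_it_it_i^*=1,\qquad\sum_it_it_i=0,\qquad t_i^*t_j+q_nt_it_j^*=\delta_{ij}.\tag{2.2}$$
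Put $T_i^+=t_i$ and $T_i^-=\sqrt q\,t_i^*$. We identify signs with $\pm1$.

The matrices $(v_{i_nj_n}\cdots v_{i_1j_1})$ restrict to pairwise inequivalent irreducible representations $v_{(n)}$ on $V_n$. The fixed vectors of $v^{\otimes k}$ are spanned by noncrossing pairings [Ba]. The definitions and the orthogonality of $v$ give
$$\sum_iT_i^\mu v_{(n)}v_{ik}=v_{(n+\mu)}T_k^\mu,\qquad v_{(n+\mu)}^*T_i^\mu v_{(n)}=\sum_kT_k^\mu v_{ik}.\tag{2.3}$$

### 2.3 A free group factor with symmetry

Let $M\cong L(\mathbb F_\infty)$ be generated by three mutually free families:

- an $N\times N$ matrix $S^0$ of free semicirculars of variance $1/N$;
- an $N\times N$ matrix $S(t)$ of free self-adjoint Brownian motions of variance $t/N$;
- a row $\mathbf c(t):V_2\to\mathbb C$ of free standard circular Brownian motions.

Let $(M_t)$ be the associated filtration.

Define $\rho:M\to A_N\bar\otimes M$ by $S^0\mapsto vS^0$, $S\mapsto vS$ and $\mathbf c\mapsto\mathbf c$. Semicircular moments are sums over noncrossing pairings, so $(\mathrm{id}\otimes\tau)\rho=\tau$ and $\rho$ is a normal homomorphism. An element $o\in O(N)$ acts by the automorphism $\sigma_o$ given by $S^0\mapsto S^0o$, $S\mapsto So$ and $\mathbf c\mapsto\mathbf c\,o^{\otimes2}$.

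Call $x\in M_N(M)$ *equivariant* if $\rho(x)=vx$ and $\sigma_o(x)=xo$. Call it *invariant* if $\rho(x)=x$ and $\sigma_o(x)=o^txo$. The invariant matrices form a von Neumann algebra $\mathcal P\subset M_N(P)$, where $P$ is the fixed algebra of $\rho$.

**Lemma 2.1.** The entries of a real equivariant unitary $x$ generate a copy of $A_N$, with $x_{ij}$ corresponding to $v_{ij}$.

*Proof.* The homomorphism $\pi:v_{ij}\mapsto x_{ij}$ satisfies $\rho\pi=(\mathrm{id}\otimes\pi)\Delta$, where $\Delta$ is the coproduct. Hence $(\mathrm{id}\otimes\tau\pi)\Delta=\tau\pi$, so $\tau\pi$ is the Haar state. ∎

### 2.4 Free stochastic calculus

A *noise* is an $N\times N$ matrix whose entries are finite sums of terms $azb$. Here $a,b\in M$, and $z$ is an entry of $S$, $\mathbf c$ or $\mathbf c^*$, regarded as a time-one increment free from $M$. Let $E$ be the conditional expectation onto $M$.

We use the calculus of Biane and Speicher [BS]. An adapted family of noises $\xi_t$, continuous in the projective tensor norm, has a stochastic integral $\int\xi_t$. The product of two differentials $\xi,\eta$ is $E[\xi\eta]\,dt$.

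Their inequality $\|\int U\#dS\|\le2\sqrt2(\int\|U\|^2dt)^{1/2}$ and Picard iteration give unique norm-continuous local solutions of equations with locally Lipschitz coefficients. If the coefficients preserve equivariance or reality, so do the iterates and the solution.

We need a variant of their inequality, proved by their method.

**Lemma 2.2.** Let $\xi_t$ be self-adjoint noises whose integrals $X_t=\int_0^t\xi_s$ lie in a von Neumann algebra $\mathcal Q\subset M_N(M)$. Suppose that $\|p\xi_tp'\|_2\le k_t\|p\|_2\|p'\|_2$ for all $p,p'\in\mathcal Q$. Then $\|X_t\|\le C\nu_t^{1/2}$, where $\nu_t=\int_0^tk_s^2\,ds$.

*Proof.* Itô's formula gives
$$\frac d{dt}\tau(X^{2m})=m\sum_{a+b=2m-2}\tau(X^a\xi X^b\xi)\le mk_t^2\sum_{a+b=2m-2}\tau(|X|^a)\tau(|X|^b).$$
We show by induction on $m$ that $\tau(X_t^{2m})\le(C_1\nu_t)^m/(2m+1)^2$. The induction hypothesis and Cauchy–Schwarz give $\tau(|X|^a)\le2(C_1\nu)^{a/2}/(a+1)^2$ for $a\le2m-2$. Also $\sum_{a+b=2m-2}(a+1)^{-2}(b+1)^{-2}\le C(2m+1)^{-2}$. Integration therefore closes the induction when $C_1$ is large. Let $m\to\infty$. ∎

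Put
$$|\!|\!|\xi|\!|\!|=\sup\{\|p\xi p'\|_2:\ p,p'\in\mathcal P,\ \|p\|_2,\|p'\|_2\le1\}.$$
For an invariant noise, both $E[\xi^*\xi]$ and $E[\xi\xi^*]$ lie in $\mathcal P$. Taking $p=1$ or $p'=1$ shows that their norms are at most $|\!|\!|\xi|\!|\!|^2$.

## 3. An approximate solution

For a unitary $u\in M_N(M)$ define
$$W_u\xi=-u\xi^tu,\qquad W_u^{-1}\xi=-(u^*\xi u^*)^t.$$
Then $\overline{W_u\xi}=W_u^{-1}\bar\xi$. If $u$ is equivariant, both maps preserve equivariance. For an integer $L\ge1$ put $G(z)=(2L+1)^{-1/2}\sum_{|k|\le L}z^k$.

**Proposition 3.1.** There is an adapted norm-continuous process of equivariant unitaries $u_t$ such that
$$x_0=\int_0^L\exp\Big(\frac{t-L}2\Big)\,G(W_{u_t})S\tag{3.1}$$
is real and equivariant, and $\|x_0-u_L\|\le C(L^{-1/2}+4^L/N)$.

*Proof.* Fix an equivariant unitary $u$ and write $W=W_u$.

The noises in $S$ embed isometrically in $L^2(\mathcal N)$, where $\mathcal N=M_N(M)\bar\otimes M_N(M)^{\mathrm{op}}$, with $S$ corresponding to $1$. Left multiplication, right multiplication and transposition all act by elements of $\mathcal N$, and $W$ is a unitary of $\mathcal N$. Since $\mathcal N$ is tracial, for $p,p'\in M_N(M)$ and a Laurent polynomial $g$ we have
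$$\|p(g(W)S)p'\|_2\le\|g\|_\infty\|p\|_2\|p'\|_2,\qquad E[(W^kS)^*W^lS]=E[S^*W^{l-k}S].\tag{3.2}$$

We claim that
$$\|E[S^*W^kS]\|\le2^{|k|}/N\qquad(k\ne0).\tag{3.3}$$
By (3.2) we may take $k>0$. Let $m$ be the scalar matrix $(\tau(u_{i_0j_1}\cdots u_{i_{k-1}j_k}))$. Expanding $W^k$ gives
$$E[S^*W^kS]_{j_kj_0}=\frac{(-1)^k}N\sum m_{(i_0\dots i_{k-1}),(j_1\dots j_k)}\;u_{i_0j_{k-1}}u_{i_{k-1}j_{k-2}}\cdots u_{i_1j_0}.$$
The matrix $m$ is a contraction whose columns are fixed by $v^{\otimes k}$. It is therefore a sum of at most $2^k$ matrices $\xi\zeta^t$ with $\|\xi\|,\|\zeta\|\le1$.

The products of $u$'s in the display are the entries of a unitary. So for one such summand, row $j_k$ of the sum has norm at most $\|\zeta_{\cdot j_k}\|$. The whole sum then has norm at most $1$, which proves (3.3).

The noise $y=G(W)S$ is real. Put $a=\frac12(u^*y-y^*u)$ and $y'=ua=\frac12(1+W)y$. Since $\|\frac12(1-z)G\|_\infty\le L^{-1/2}$, (3.2) and (3.3) give
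$$\|p(y-y')p'\|_2\le L^{-1/2}\|p\|_2\|p'\|_2,\qquad\|E[y'^*y']-1\|\le L^{-1}+C4^L/N.\tag{3.4}$$

The matrix $S^{0*}S^0$ has the free Poisson law of rate one, which has no atom. So the polar part $u_0$ of $S^0$ is an equivariant unitary. Starting there, solve
$$du=ua+\tfrac12uE[a^2]\,dt,$$
where $a=a(u)$ is given by the polynomial formulas above. As $a^*=-a$, Itô's formula gives $d(uu^*)=0$. The solution is therefore unitary and global. Moreover
$$u_L-x_0=\exp(-L/2)u_0+\int_0^L\exp\Big(\frac{t-L}2\Big)\Big(y'-y+\tfrac12u(1-E[y'^*y'])\,dt\Big).$$
Now use (3.4), and apply Lemma 2.2 to the self-adjoint and skew-adjoint parts of $y'-y$. ∎

## 4. Removing the error

Put $e=x^*x-1$ and $\kappa=\varepsilon^{-1/8}$. Let $\mathcal U$ be the set of real equivariant $x$ with $\|e\|<2\varepsilon$.

**Proposition 4.1.** For $N$ large and $\varepsilon$ small, there is a bounded, locally Lipschitz map $x\mapsto y(x)$ from $\mathcal U$ to the real equivariant noises. The coefficients of $y(x)$ lie in the C\*-algebra generated by the entries of $x$. With $s=\tau(y^*y+\kappa e)$, we have
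$$\|y\|_2\le C,\qquad|\!|\!|x^*y+y^*x|\!|\!|\le C\varepsilon,\qquad E[y^*y]=s-\kappa e+O((q\kappa+1)\varepsilon).$$

The projective norm bound and the Lipschitz constants may depend on $N$ and $\varepsilon$. The proof occupies Sections 5 and 6.

**Proof of Theorem (A).** Start from an adapted real equivariant $x$ with $\|e\|\le\varepsilon$. Solve $dx=y(x)-\frac12s(x)x\,dt$, measuring time from the start. While $x\in\mathcal U$, Itô's formula gives
$$de=(x^*y+y^*x)-\kappa e\,dt+O((q\kappa+1)\varepsilon)\,dt.$$
Multiply by $\exp(\kappa t)$ and apply Lemma 2.2 with $\mathcal Q=\mathcal P$. This yields
$$\|e_t\|\le\big(\exp(-\kappa t)+C(q+\kappa^{-1/2})\big)\varepsilon\le\big(\exp(-\kappa t)+\tfrac1{10}\big)\varepsilon.$$
So the solution stays in $\mathcal U$ and can be continued. At time $1/\kappa$ the error is at most $\varepsilon/2$. By the Itô isometry, $x$ has moved by at most $C\kappa^{-1/2}=C\varepsilon^{1/16}$ in $\|\cdot\|_2$.

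Fix a small absolute constant $\varepsilon_0$. Choose $L$, and then $N_0$, so that $\|x_0^*x_0-1\|\le\varepsilon_0$ in Proposition 3.1. Beginning at time $L$, repeat the step above with $\varepsilon=2^{-j}\varepsilon_0$ for $j=0,1,\dots$.

The resulting matrices are uniformly bounded, and their displacements are summable. They converge in $\|\cdot\|_2$ to a real equivariant unitary $x_\infty$ with
$$\|x_\infty-x_0\|_2\le C\varepsilon_0^{1/16}<\tfrac1{10}.\tag{4.1}$$
Lemma 2.1 embeds $A_N$ in $M\cong L(\mathbb F_\infty)\subset L(\mathbb F_2)$. ∎

## 5. Construction of the noise

Fix the parameters
$$R=\kappa^2,\qquad r=1-R^{-1},\qquad\lambda=\kappa\varepsilon,\qquad f=-\kappa e/2.$$
Then $\|f\|\le\lambda$, $\lambda/\sqrt R=\varepsilon$ and $\varepsilon R^2\le1$. Both $\varepsilon R^2\lambda$ and $(R\lambda)^2$ are at most $\varepsilon$.

### 5.1 Graded operators

A *graded operator* of degree $d$ is a bounded sequence $b_n\in B(V_n,V_{n+d})\otimes M$, depending on $x\in\mathcal U$. We also allow the target $V_{n+d}\otimes V_2$. The operators $t_i$ and $v_{(n)}$ ignore this extra factor. Call $b$ *covariant* if $\rho(b_n)=v_{(n+d)}b_n$ for every $n$.

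We use the seminorm $\|b\|=\limsup_n\sup_x\|b_n(x)\|$, and algebraic identities are meant modulo its kernel. All other norms in Sections 5 and 6 also include the supremum over $x$. By (2.2), the $2\times N$ matrix $T$ with rows $T^+,T^-$ is then unitary.

Let $\operatorname{tr}_n$ be the normalized partial trace over $V_n$. For a graded operator $b$ and a row $B=(B_j)$ of graded operators, put
$$\|b\|_\omega=\limsup_n\|\operatorname{tr}_n(b^*b)\|^{1/2},\qquad\Omega_n(B)=(\operatorname{tr}_nB_j^*B_k)_{jk},\qquad\|B\|_\Omega=\limsup_n\|\Omega_n(B)\|^{1/2}.$$
Both seminorms are dominated by $\|\cdot\|$. Define
$$Q^\mu(b)=T^\mu(1\otimes b)x,\qquad\tilde\Lambda(b)=T(1\otimes b)xT^*=\begin{pmatrix}\tilde\alpha b&\tilde\beta b\\ \tilde\gamma b&\tilde\delta b\end{pmatrix}.$$
These maps have norm at most $1+\varepsilon$, and they preserve covariance by (2.3). We have
$$\|Q^+(b)\|_\Omega\le2\|b\|_\omega,\qquad\|bT^-\|_\Omega\le q\|b\|_\omega.\tag{5.1}$$
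The first bound follows from $Q^+(b)^*Q^+(b)\le x^*(1\otimes b^*b)x$. For the second, cycle the scalar operators in the trace and use (2.2). Up to $o(1)$, the matrix $\Omega_n(bT^-)$ equals $q^2\operatorname{tr}_{n-1}(b^*b)1$ minus the positive matrix $q^4\Omega_{n-2}(bT^+)$.

The identity $T_i^-T_j^++qT_i^+T_j^-=\sqrt q\,\delta_{ij}$ and the reality of $x$ give
$$Q^-(\tilde\alpha b'+q^{-1}\tilde\beta b)=(bT^++b'T^-)x^*x-Q^+(q\tilde\gamma b'+\tilde\delta b).\tag{5.2}$$
Used on the right, the same identity gives
$$\tilde\Lambda^{\mu-}(\tilde\alpha b)+q\tilde\Lambda^{\mu+}(\tilde\beta b)=\sqrt q\sum_{i,j}T_i^\mu t_j\,b\,(xx^*)_{ji}.$$
Here the row $(T_i^\mu t_j)$ has norm $1$, and the column formed by all entries of $xx^*-1$ has norm at most $2\sqrt N\varepsilon$. This formula, and (5.2) multiplied on the right by $T^{\pm*}$, give
$$\begin{aligned}
\tilde\beta\tilde\alpha+q\tilde\alpha\tilde\beta&=O(\varepsilon),&\qquad\tilde\delta\tilde\alpha+q\tilde\gamma\tilde\beta&=1+O(\varepsilon),\\
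\tilde\gamma\tilde\alpha+q\tilde\alpha\tilde\gamma&=O(\varepsilon),&\tilde\delta\tilde\alpha+q\tilde\beta\tilde\gamma&=1+O(\varepsilon),\\
q^{-1}\tilde\delta\tilde\beta+\tilde\beta\tilde\delta&=O(\varepsilon),&q^{-1}\tilde\gamma\tilde\beta+\tilde\alpha\tilde\delta&=1+O(\varepsilon).
\end{aligned}\tag{5.3}$$

### 5.2 Approximate irreducible representations

**Lemma 5.1.** There are covariant unitaries $U_n\in B(V_n)\otimes M$ with $\tilde\Lambda(U)=1\otimes U+O(\varepsilon)$.

*Proof.* Put $U_0=1$. On $\mathbb C^N\otimes V_n$, let $Y_n=(1\otimes U_n)(x\otimes1)$ and $\pi_n=1-p_{n+1}$. Put $k_n=\|p_{n+1}Y_n\pi_n\|$, so $k_0=0$.

If $k_n$ is small, then $p_{n+1}Y_np_{n+1}$ is within $C(\varepsilon+k_n^2)$ of its unitary polar part. We take this polar part as $U_{n+1}$.

The map $\sqrt{q_{n+1}}(1\otimes p_{n+1})\cup_1$ is an isometry from $V_n$ onto the range of $\pi_{n+1}$. Hence
$$k_{n+1}\le\sqrt q\,\big\|p_{n+2}(1\otimes Y_n)(x\otimes1)(1\otimes(1-\pi_n))\cup_1\big\|+C(\varepsilon+k_n^2).$$
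In the term with $1$, the two copies of $x$ turn $\cup_1$ into the column of entries of $xx^*$. Since $p_{n+2}\cup_1=0$, this term is $O(\sqrt N\varepsilon)$.

The term with $\pi_n$ is at most $k_n\|x\|\,\|(1\otimes\pi_n)\cup_1\|\le2\sqrt q\,k_n$, because the partial trace of $\pi_n$ over $\mathbb C^N$ is $q_n$. Thus $k_{n+1}\le2qk_n+C(\varepsilon+k_n^2)$, and $k_n=O(\varepsilon)$ by induction.

We have shown that $\tilde\alpha U=U+O(\varepsilon)$ and $\tilde\beta U=O(\varepsilon)$. The middle row of (5.3) gives $(1+q\tilde\alpha)\tilde\gamma U=O(\varepsilon)$, so $\tilde\gamma U=O(\varepsilon)$. It then gives $\tilde\delta U=U+O(\varepsilon)$. ∎

Let $\iota:V_{n+2}\to V_n\otimes V_2$ be the inclusion. It commutes with every $t_i^*$. It also commutes with every $t_i$, in our asymptotic sense. Indeed, for the scalar matrix $x=1$ the relations (5.3) are exact and $\tilde\alpha\iota=\iota$. The first relation gives $\tilde\beta\iota=0$, so $T^+(1\otimes\iota)=\iota T^+$.

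Consequently $K=(U\otimes1)\iota$ is a covariant isometry of degree $-2$, and
$$\tilde\Lambda(K)=1\otimes K+O(\varepsilon).\tag{5.4}$$

### 5.3 The main estimate

Let $u=x|x|^{-1}$, and define the homomorphism $\theta:P\to M_N(P)$ by $\theta(p)=u^*(1\otimes p)u$. Let $\mathcal A_d$ be the closed span of the degree $d$ monomials in $t_i,t_i^*$ with coefficients in $P$. Letting $\theta$ act on coefficients, define contractions $\alpha,\beta,\gamma,\delta$ by
$$\Lambda(b)=T\theta(b)T^*=\begin{pmatrix}\alpha b&\beta b\\ \gamma b&\delta b\end{pmatrix}.$$
Since $(1\otimes b)u=u\theta(b)$ and $u=x+O(\varepsilon)$, (5.4) gives
$$\tilde\Lambda(Kb)=(1\otimes K)\Lambda(b)+O(\varepsilon\|b\|).\tag{5.5}$$
In particular $\beta\alpha+q\alpha\beta=O(\varepsilon)$.

On $\mathcal A_0$ the limit $\omega=\lim_n\operatorname{tr}_n$ exists. For multi-indices of length $k$, we have $\omega(t_It_J^*)=(p_k)_{JI}/d_k$. If $b$ has degree $d$, $b'$ has degree $-d$, and one of them has scalar coefficients, then $\omega(b'b)=q^{-d}\omega(bb')$. Put $\Omega(b)=(\omega(t_j^*bt_k))_{jk}$.

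**Lemma 5.2.** Let $F=\sum t_if_{ij}t_j^*$, and put
$$H=(1-r\alpha)^{-1}(1-\delta)F,\qquad H'=(1-r\alpha)^{-1}\beta^2F.$$
Then
$$\|H\|_\omega+\|H'\|_\omega\le C\sqrt R\,\lambda,\qquad\Omega(\delta F+H)=f+O(q\lambda+\varepsilon).$$

The trivial bound for $H$ and $H'$ is $CR\lambda$. The gain of $\sqrt R$ is what allows $\kappa\to\infty$. The lemma is proved in Section 6.

### 5.4 The linearized equation

Put $X=KF$, $Y=(1-r\tilde\alpha)^{-1}(1-\tilde\delta)X$ and $b_0=\tilde\delta X+Y$. Define
$$b^{++}=K+b_0,\qquad b^{+-}=\tilde\beta Y,$$
$$b^{-+}=\tilde\alpha b^{+-}+q^{-1}\tilde\beta b_0,\qquad b^{--}=q^{-1}(1-r\tilde\alpha)^{-1}\tilde\beta b^{-+}.$$
The inverse $(1-r\tilde\alpha)^{-1}$ is a Neumann series of norm at most $2R$, and it is a finite sum on each $V_n$. Each $b^{\mu\nu}$ is covariant of degree $-\mu-\nu$. Put $B^\mu=\sum_\nu b^{\mu\nu}T^\nu$.

**Lemma 5.3.** We have
$$\|b_0\|+q^2\|b^{--}\|\le CR\lambda,\qquad\|b^{+-}\|+q\|b^{-+}\|\le C\lambda.$$
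The rows $D^\nu=B^\nu-\sum_\mu Q^\mu(b^{\mu\nu})$ satisfy $\|D^+\|_\Omega+q\|D^-\|_\Omega\le C\varepsilon$.

*Proof.* Put $\vartheta=\lambda/R\le\varepsilon$. We have $\|Y\|\le CR\lambda$, so $\varepsilon\|Y\|\le C\vartheta$. The definition of $Y$ and (5.3) give
$$(1-\tilde\alpha)Y=(1-\tilde\delta)X-R^{-1}\tilde\alpha Y,\qquad(1+rq\tilde\alpha)\tilde\beta Y=\tilde\beta(1-\tilde\delta)X+O(\vartheta).\tag{5.6}$$
Hence $\tilde\beta Y$ and $\tilde\beta\tilde\alpha Y$ are $O(\lambda)$. It follows that
$$\begin{aligned}qb^{-+}&=\tilde\beta\big(\tilde\delta X+(1-\tilde\alpha)Y\big)+O(\vartheta)=\tilde\beta X+O(\vartheta),\\ q^2b^{--}&=(1-r\tilde\alpha)^{-1}\tilde\beta^2X+O(\lambda).\end{aligned}\tag{5.7}$$
This proves the size bounds. By (5.5) and the resolvent identity,
$$Y=KH+O(\varepsilon),\qquad b_0=K(\delta F+H)+O(\varepsilon),\qquad q^2b^{--}=KH'+O(\lambda).\tag{5.8}$$

*The row $D^+$.* By (5.2) and (5.4),
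$$D^+=-Q^+(b_0-q\tilde\gamma\tilde\beta Y-\tilde\delta b_0)+O(\varepsilon).$$
By (5.3) and (5.6), the argument of $Q^+$ equals
$$\tilde\delta\big((1-\tilde\delta)X-(1-\tilde\alpha)Y\big)+O(\vartheta)=R^{-1}\tilde\delta\tilde\alpha Y+O(\vartheta)=R^{-1}Y+O(\vartheta).$$
Now (5.1), (5.8) and Lemma 5.2 give $\|D^+\|_\Omega\le C(\varepsilon+\lambda/\sqrt R)\le C\varepsilon$.

*The row $D^-$.* Apply (5.2) to the equation $b^{--}=r\tilde\alpha b^{--}+q^{-1}\tilde\beta b^{-+}$. With $b_1=qr\tilde\gamma b^{--}+\tilde\delta b^{-+}$, we get
$$D^-=R^{-1}b^{--}T^--(b^{-+}T^++rb^{--}T^-)e-Q^+(b^{+-}-b_1).$$
Applying $\tilde\gamma$ to the same equation gives
$$(1+rq\tilde\alpha)\tilde\gamma b^{--}=(1-\tilde\alpha\tilde\delta)b^{-+}+O(\vartheta/q^2).$$
By (5.7) and the last row of (5.3),
$$(1+rq\tilde\alpha)b_1=(qr+\tilde\delta)b^{-+}+O(\vartheta/q)=\tilde\beta(1-\tilde\delta)X+O(\vartheta/q).$$
Comparison with (5.6) yields $b^{+-}-b_1=O(\vartheta/q)$. By (5.1), (5.8) and Lemma 5.2,
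$$q\|D^-\|_\Omega\le R^{-1}\|q^2b^{--}\|_\omega+C\varepsilon\le C\varepsilon.\qquad∎$$

### 5.5 Proof of Proposition 4.1

**Noises from graded operators.** Given $A_i:V_n\to V_m$ and $B_j:V_m\to V_n\otimes V_2$ with coefficients in $M$, define the noise
$$[A|B]_n=\big(\operatorname{Tr}_{V_m}(A_i(1\otimes\mathbf c)B_j)\big)_{ij}.$$
Suppose all $A_i^*$ and $B_j$ are covariant. The invariance of $\tau$ and Schur's lemma for $v_{(n)}$ give
$$\begin{aligned}
E\big([A|B]_n^*[A'|B']_{n'}\big)_{jk}&=\delta_{nn'}\,d_n^{-1}\operatorname{Tr}\Big(B_j^*B'_k\sum_i\tau(A'_iA_i^*)\Big),\\
E\big([A|B]_n[A'|B']_{n'}^*\big)_{ik}&=\delta_{nn'}\,d_n^{-1}\operatorname{Tr}\Big(A_iA_k'^*\sum_j\tau(B_j'^*B_j)\Big).
\end{aligned}\tag{5.9}$$
For $p,p'\in\mathcal P$ we have $p[A|B]_np'=[pA|Bp']_n$. So different values of $n$ remain orthogonal after this multiplication, and
$$\|p[A|B]_np'\|_2^2\le\frac{d_m}{d_n}\,\Big\|\sum_i\tau\big((pA)_i(pA)_i^*\big)\Big\|\;\|\Omega_m(B)\|\,\|p'\|_2^2.$$

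The middle factor is at most $C\|Z\|^2\|p\|_2^2$ in the two cases we need.

- If $A_i=T_i^\nu Z$, use $\tau((p^*p)_{jk})=\delta_{jk}\|p\|_2^2$, which follows from $O(N)$-invariance.
- If $A_l=\sum_ix_{il}ZT_i^-$, use $\|(T_i^-T_j^{-*})_{ij}\|\le q$. This gives the bound $qN\|Z\|^2\|px^*\|_2^2$.

In both cases, as $n\to\infty$,
$$|\!|\!|\sqrt q\,[A|B]_n|\!|\!|\le Cq^{(n+1-m)/2}\,\|Z\|\,\|B\|_\Omega+o(1).\tag{5.10}$$

**Definition of $y$.** Put $Z^{\mu\nu}=(\tilde\Lambda^{\nu\mu}(U)-\delta_{\mu\nu}U)^*$, which is $O(\varepsilon)$ by Lemma 5.1. Since $T$ is unitary,
$$\sum_lx_{il}T_l^\mu U^*=U^*T_i^\mu+Z^{\mu+}T_i^++Z^{\mu-}T_i^-.\tag{5.11}$$
For an integer $\ell$ put $\chi_n=(-1)^n\sqrt{q/\ell}$ when $\ell\le n<2\ell$, and $\chi_n=0$ otherwise. Define
$$a=\sum_{n,\mu}\chi_n[T^\mu U^*|B^\mu]_n,\qquad\eta=\sum_{n,\mu}\chi_n[U^*T^\mu+Z^{\mu+}T^+|B^\mu]_n,\qquad y=\eta+\bar\eta.$$
We fix $\ell=\ell(N,\varepsilon)$ so large that every term that is $o(1)$ as $\ell\to\infty$ is at most $\varepsilon$, uniformly on $\mathcal U$.

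By (2.3), $\rho(\eta)=v\eta$. The automorphism $\sigma_o$ multiplies $U$ and each $b^{\mu\nu}$ on the right by a tensor power of $o$. It also multiplies $b^{\mu\nu}$ by $(o^{\otimes2})^{-1}$ on the extra factor $V_2$, which cancels its action on $\mathbf c$. Thus $\eta$ and $y$ are equivariant, and $a$ is invariant.

Their coefficients come from $x$ by finitely many algebraic operations and polar decompositions of near-unitaries. This gives the required boundedness and Lipschitz dependence.

**The linear term.** All errors in this paragraph are in $|\!|\!|\cdot|\!|\!|$. Lemma 5.3 and (5.1) give $\|B^+\|_\Omega\le C$ and $q\|B^-\|_\Omega\le CR\lambda$. Hence $|\!|\!|a|\!|\!|\le C$ by (5.10). By (5.11) and (5.10),
$$x^*\eta=(1+e)a-\sum_{n,\mu}\chi_n\,x^*[Z^{\mu-}T^-|B^\mu]_n+o(1)=a+O(\varepsilon).$$
Cycling scalar operators in the trace gives
$$\eta^tx=\sum_{n,\mu,\nu}\chi_n\Big([T^\nu U^*|Q^\mu(b^{\mu\nu})]_{n+\mu}+[T^\nu Z^{\mu+}|Q^+(b^{\mu\nu})]_{n+1}\Big).$$
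The second terms contribute $O(\varepsilon)$ by (5.10), since $q^{(2-\mu-\nu)/2}\|b^{\mu\nu}\|\le C$.

In the first terms, shift $n$ by $\mu$. This changes the sign of $\chi_n$, up to boundary terms that are $o(1)$. Lemma 5.3 and (5.10) then give $\eta^tx=-a+O(\varepsilon)$.

Finally, $x^*y+y^*x$ is the sum of $x^*\eta+\eta^tx$ and its adjoint. So it is $O(\varepsilon)$.

**The quadratic term.** Since $\mathbf c$ is circular, $E[y^*y]=E[\eta^*\eta]+E[\eta^t\eta^{t*}]$. The estimates just proved and $xx^*=1+O(\varepsilon)$ give
$$E[y^*y]=E[a^*a]+E[aa^*]+O(\varepsilon).$$
In particular $\|y\|_2\le C$.

By (5.9) and the unitarity of $U$, the matrix $E[aa^*]$ has scalar entries. Being invariant, it is a multiple of $1$.

Also by (5.9), $E[a^*a]$ is the average over $n$ of $\Omega_{n+1}(B^+)+q^2\Omega_{n-1}(B^-)$, up to $o(1)$. Expand $B^+=KT^++b_0T^++b^{+-}T^-$. The terms are as follows.

- The term quadratic in $K$ is a multiple of $1$.
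- The terms without $K$, including $q^2\Omega_{n-1}(B^-)$, are $O((R\lambda)^2)=O(\varepsilon)$.
- The cross terms of $K$ with $b^{+-}$ are $O(q\lambda)$, by (5.1).
- The cross terms of $K$ with $b_0$ sum to $2f+O(q\lambda+\varepsilon)$, by (5.8) and Lemma 5.2.

Since $2f=-\kappa e$, the matrix $E[y^*y]+\kappa e$ is within $O((q\kappa+1)\varepsilon)$ of a scalar. It is therefore equally close to its trace $s$. ∎

## 6. Proof of Lemma 5.2

We split $\mathcal A_d$ into orthogonal levels. Above the bottom level, $\alpha$ acts as a shift up to summable errors. The bottom level needs a separate computation in each of the degrees $d=0$ and $d=4$.

### Step 1. Tensors

For $g\in(\mathbb C^N)^{\otimes m}\otimes P$, put $|g|=\|\sum_Ig_I^*g_I\|^{1/2}$. Define $(\theta g)_{iIj}=\theta_{ij}(g_I)$, so that $|\theta g|\le\sqrt N|g|$. For $m=a+b$ put
$$w_{a,b}(g)=\sum t_{i_1}\cdots t_{i_a}t_{j_1}^*\cdots t_{j_b}^*\,g_{i_1\dots i_aj_1\dots j_b}.$$
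Then $\alpha w_{a,b}(g)=w_{a+1,b+1}(\theta g)$, and (2.2) gives
$$w_{a,b}(\cup_ig)=\delta_{ia}\,w_{a-1,b-1}(g).\tag{6.1}$$
The norm of $w_{a,b}(g)$ is at most the norm of $g$ as an operator matrix whose last $b$ indices label the columns. Moving one index between the rows and the columns costs a factor of at most $\sqrt N$.

We have $\theta^2(p)=\mathbf u^*(1\otimes p)\mathbf u$ for the unitary $\mathbf u=(u_{i_2j_2}u_{i_1j_1})$. Replacing $u$ by $x$ shows that $\mathbf u\cup=\cup+O(\sqrt N\varepsilon)$. So for every matrix $p$ over $P$,
$$\|\theta^2(p)\cup-\cup p\|+\|\cap\theta^2(p)-p\cap\|\le C\sqrt N\varepsilon\|p\|.\tag{6.2}$$
Thus a cap on two adjacent indices created by $\theta$ on the same side becomes a cup in the mirror position, up to this error.

### Step 2. Levels

The *level* $b$ of $\mathcal A_d$ is $w_{a,b}(V_{a+b}\otimes P)$, where $a=b+d$. By (2.2) and (6.1), the levels span a dense subspace.

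The pairing $\omega(X^*Y)$ is computed by Temperley–Lieb morphisms. So distinct levels are orthogonal, and on each level the pairing is a multiple of $\sum g_I^*g'_I$.

To find that multiple, sum $\operatorname{Tr}_{V_n}(w_{a,b}(g)^*w_{a,b}(g))$ over an orthonormal basis of $V_{a+b}$. The result is the theta net [KL]
$$\frac{[n+a+1]!\,[n-b]!\,[a]!\,[b]!}{[n+d]!\,[n]!\,[a+b]!}\asymp q^{-n-a},$$
where we used $[k]!\asymp q^{-k(k-1)/2}(1-q^2)^{-k}$. Dividing by $d_nd_{a+b}$ gives
$$\|w_{a,b}(g)\|_\omega\asymp q^{b/2}|g|\qquad(g\in V_{a+b}\otimes P).\tag{6.3}$$

Let $\Pi_b$ be the projection onto level $b$. It is contractive for $\|\cdot\|_\omega$.

**Claim.** If $X$ lies in levels $0,1,2$ and $Y=(1-r\alpha)^{-1}X$, then
$$\|Y\|_\omega\le C\sqrt R\,(\|X\|+\|\Pi_0Y\|_\omega).\tag{6.4}$$

*Proof.* Let $\alpha_\uparrow$ be the part of $\alpha$ that raises the level by one. For $g\in V_m\otimes P$ with $m=a+b$, we have $\alpha_\uparrow^kw_{a,b}(g)=w_{a+k,b+k}(p_{m+2k}\theta^kg)$. As $\theta^k$ is a homomorphism,
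$$|p_{m+2k}\theta^kg|\le|(1\otimes p_k)\theta^kg|\le d_k^{1/2}|g|.$$
By (6.3), the powers of $\alpha_\uparrow$ are uniformly bounded on each level.

Now let $b\ge1$. Apply the mirrored adjoint of (2.1) to the first $m+1$ indices of $\theta g$. By (6.1) only one cup survives, so
$$\alpha w_{a,b}(g)=w_{a+1,b+1}\big((p_{m+1}\otimes1)\theta g\big)+w_{a,b}(g'),$$
where $g'\in V_{m-1}\otimes\mathbb C^N\otimes P$ and $|g'|\le q^{a+1}N|g|$. Similarly, for $\zeta\in V_{a'+b'-1}\otimes\mathbb C^N\otimes P$, the adjoint of (2.1) gives
$$w_{a',b'}(\zeta)=w_{a',b'}(p_{a'+b'}\zeta)+w_{a'-1,b'-1}(\zeta'),$$
where $\zeta'\in V_{a'+b'-2}\otimes P$ and $|\zeta'|\le q^{b'}\sqrt N|\zeta|$. Apply this to both terms above and use (6.3). We find that $\alpha-\alpha_\uparrow$ maps level $b$ into levels $b$ and $b-1$, with norm at most $Cq^b$.

Put $Y_b=\Pi_bY$ and $y_*=\sup_b\|Y_b\|_\omega<\infty$. For $b\ge1$, the equation $Y=X+r\alpha Y$ gives
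$$Y_b=r\alpha_\uparrow Y_{b-1}+S_b,\qquad\|S_b\|_\omega\le\|\Pi_bX\|_\omega+Cq^by_*.$$
Iterating, we obtain
$$\|Y_b\|_\omega\le Cr^b\big(\|Y_0\|_\omega+\|X\|+qy_*\big).$$
Since $q$ is small, taking the supremum over $b$ lets us absorb the term $qy_*$. Summing squares proves (6.4). ∎

To compute $\Pi_0$, let $A$ be a multi-index of length $d$. Then
$$\omega(t_A^*t_It_J^*)=q^{-d}(p_a)_{AJ,I}/d_a.$$
Thus $\omega(t_A^*w_{a,b}(g))$ is $q^{-d}/d_a$ times the $A$-component of $b$ nested caps applied to $(p_a\otimes1)g$, starting with $\cap_a$. Substituting (2.1) gives, for $b\ge1$,
$$\Pi_0w_{a,b}(g)=\sum_{i=1}^a(-1)^{a-i}\frac{[i]}{[a+1]}\,\Pi_0w_{a-1,b-1}(\cap_ig).\tag{6.5}$$

### Step 3. Degree four

For a 2-tensor $g$, put
$$\Phi_k(g)=\Pi_0\alpha^kw_{4,0}(\theta g)=\Pi_0w_{k+4,k}(\theta^{k+1}g).$$
Let $m_k\le1$ be the best constant in $\|\Phi_k(g)\|_\omega\le m_k\sqrt N|g|$. For $k\ge2$ apply (6.5), whose coefficients are at most $q^{k+5-i}$. There are three kinds of terms.

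- For $i=k+4$, (6.2) gives $\cap_5\theta^2g=\cup_1g+O(\sqrt N\varepsilon|g|)$. The cup is killed by (6.1).
- For $k+1\le i\le k+3$, the term is $\Phi_{k-1}(\cap_{i-k}\theta g)$, and $|\cap_{i-k}\theta g|\le N|g|$.
- For $i\le k$, (6.2) replaces the tensor by $\cup_{2k+2-i}\theta^{k-1}g$. The error in $w_{k+3,k-1}$ is at most $CN\sqrt N\varepsilon|g|$, since two column indices must become row indices. By (6.1) only $i=k-1$ survives, and it gives $\Phi_{k-2}(g)$.

Hence $m_k\le Cq\max(m_{k-1},m_{k-2})+C\varepsilon$. It follows that $m_k\le C(2^{-k}+\varepsilon)$ and $\sum_kr^km_k\le C$.

By (2.2), $\beta F=\sqrt q\,\big(w_{2,0}(g)-q\alpha w_{2,0}(f)\big)$ with $g=\cap_3\theta f$. Both $|g|$ and $|f|$ are at most $\sqrt N\lambda$. Therefore
$$\beta^2F=q\,w_{4,0}(\theta g)+q^3\alpha w_{4,0}(\theta f)+O(\varepsilon\lambda).$$
Apply (6.4) to the first two terms, and the bound $\|(1-r\alpha)^{-1}\|\le R$ to the error. This gives $\|H'\|_\omega\le C\sqrt R\lambda$.

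### Step 4. Degree zero

Here $\Pi_0=\omega$. For $g\in M_N(P)$ put $\Theta g=\cap_1\theta g$, that is, $(\Theta g)_{jk}=\sum_i\theta_{ik}(g_{ij})$. One cap and one moved index give $\|\Theta g\|\le N\|g\|$.

We first show that
$$\|\operatorname{tr}\Theta^{j+1}f-\operatorname{tr}\Theta^jf\|\le CN^j\varepsilon\lambda\qquad(j\ge0).\tag{6.6}$$
Replacing $u$ by $x$ in $\operatorname{Tr}\Theta f=\sum u_{li}^*f_{ij}u_{lj}$ gives $\operatorname{tr}\Theta f=\operatorname{tr}(xfx^*)+O(\varepsilon\lambda)$. Now $xex^*=xx^*-1+O(\varepsilon^2)$, and $\operatorname{Tr}(xx^*)=\operatorname{Tr}(x^*x)$ because $x$ is real. This proves the case $j=0$.

Next, $\operatorname{Tr}\Theta^2g=\cap_1\cap_2\cap_5\theta^2g$. So (6.2) gives $\operatorname{tr}\Theta^2g=\operatorname{tr}g+O(N\varepsilon\|g\|)$. Summing these errors proves (6.6).

Put $\omega_k=\omega\alpha^k$ and $\Sigma=\sum_kr^k\omega_k$. Then $\|\Sigma\|\le R$ and $\Sigma(\alpha X)=\Sigma(X)+O(\|X\|)$. Define
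$$D_k(g)=\omega_{k-1}\big(w_{1,1}(g)-\operatorname{tr}g\big),\qquad D(g)=\sum_{k\ge1}r^{k-1}D_k(g).$$
Note that $D_1=0$ and $\|D(g)\|\le2R\|g\|$.

For $k\ge2$, apply (6.5) to $w_{k,k}(\theta^{k-1}g)$. The cap $i=k$ produces $\operatorname{Tr}g$, and the cap $i=k-1$ produces $\Theta g$. For $i\le k-2$, (6.2) produces $\cup_{2k-2-i}$, which is killed by (6.1). Since $N[k]=[k+1]+[k-1]$, we obtain
$$D_k(g)=\frac{[k-1]}{[k+1]}\Big(\omega_{k-1}(\operatorname{tr}g)-\omega_{k-2}(\operatorname{tr}\Theta g)-D_{k-1}(\Theta g)\Big)+O(q^2\varepsilon\|g\|).$$
The coefficient is $q^2+O(q^{2k})$. Summing against $r^{k-1}$ gives
$$\|D(g)\|\le q^2\big(\|D(\Theta g)\|+R\|\operatorname{tr}g-\operatorname{tr}\Theta g\|+C\|g\|\big).$$
Iterate this, using (6.6) and $q^2N<1/2$. The result is
$$D(f)=O(q^2\lambda),\qquad D(\Theta f)=O(q\lambda).\tag{6.7}$$

Normal ordering with (2.2), and the fact that $f=f^*$, give
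$$\delta F=qN\operatorname{tr}\Theta f-q^2w_{1,1}(\Theta f)-q^2w_{1,1}(\Theta f)^*+q^3N\alpha(\operatorname{tr}f)-q^4\alpha F.$$
Apply $\Sigma$ to $(1-\delta)F$, and use (6.6) and (6.7):
$$\omega(H)=(1-qN+2q^2-q^3N+q^4)\,\Sigma(\operatorname{tr}f)+O((q^2+R\varepsilon)\lambda).$$
The coefficient of $\Sigma(\operatorname{tr}f)$ vanishes, because $qN=1+q^2$. Thus
$$\omega(H)=O(q^2\lambda+\varepsilon),\tag{6.8}$$
and (6.4) gives $\|H\|_\omega\le C\sqrt R\lambda$.

### Step 5. The value of $\Omega$

Let $\pi^\pm=T^{\pm*}T^\pm$. Then $\pi^++\pi^-=1$ and $\omega(\pi^-)=q/N$. So
$$\Omega(F)=\omega(\pi^+f\pi^+)=f+O(q^2\lambda).$$
Since $\delta F+H=F+r\alpha H$, it remains to bound $\Omega(\alpha H)$.

From $(1+rq\alpha)\beta H=\beta(1-\delta)F+O(\varepsilon R\lambda)$ we get $\beta H=O(\lambda)$. Multiply the identity $(\alpha H)T^+=T^+\theta(H)-(\beta H)T^-$ on the left by $T^{+*}$, and apply $\omega$. By (5.1) and $\omega(t_it_j^*H)=q\,\Omega(H)_{ji}$,
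$$\Omega(\alpha H)=\theta(\omega H)-q^2\Theta\Omega(H)+O(q\lambda).$$
Finally, $\|q^2\Theta\Omega(H)\|\le q^2N(2\lambda+\|\Omega(\alpha H)\|)$. Together with (6.8), this gives $\Omega(\alpha H)=O(q\lambda+\varepsilon)$. ∎

This completes the proof of Theorem (A).

## 7. The entropy

Let $\mathcal X_n$ be the real Hilbert space of $N\times N$ matrices with Hermitian $n\times n$ entries, under $\|\cdot\|_2$. Its dimension is $D=N^2n^2$.

For a neighbourhood $\mathcal O$ of the law of $(v_{ij})$, let $\Gamma_n(\mathcal O)\subset\mathcal X_n$ consist of the matrices whose entries have norm at most $2$ and law in $\mathcal O$. Let $K_\varepsilon(n,\mathcal O)$ be the least number of $U(n)$-conjugation orbits in $\Gamma_n(\mathcal O)$ whose $\varepsilon$-neighbourhoods cover it. Then [HJK1, §2.2]
$$h(A_N)=\sup_{\varepsilon>0}h_\varepsilon,\qquad h_\varepsilon=\inf_{\mathcal O}\limsup_nn^{-2}\log K_\varepsilon(n,\mathcal O).$$

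### 7.1 The lower bound

Recall that $L$ is an absolute constant. By (3.1) and (4.1), there is a Riemann sum
$$x'=\sum_ka_kG(W_{u_{t_k}})S^{(k)},\qquad\sum_ka_k^2\le1,\qquad\|x'-x_\infty\|_2<\tfrac1{10}.$$
Here $S^{(k)}$ is the normalized increment of $S$ on $[t_k,t_{k+1}]$.

Choose a free semicircular family generating $M$ that contains the entries of every $S^{(k)}$, and such that each $M_{t_k}$ is generated by a subfamily. Fix $\mathcal O$.

Approximate each $u_{t_k}$ in $\|\cdot\|_2$ by $\exp(iP_k)$, where $P_k$ is a self-adjoint matrix of polynomials in the generators of $M_{t_k}$. Approximate the entries of $x_\infty$ by self-adjoint polynomials, truncated to $[-1,1]$ by functional calculus. Now substitute independent GUE matrices for the generators.

By Voiculescu's asymptotic freeness, we obtain random matrices $X\in\mathcal X_n$ and
$$X'=\sum_ka_kG(W_{U_k})S_n^{(k)}$$
such that $X\in\Gamma_n(\mathcal O)$ and $\|X-X'\|_2<1/10$ with probability tending to one. Each $S_n^{(k)}$ is Gaussian in $\mathcal X_n$ with covariance $D^{-1}$. It is independent of $U_k$ and of the earlier summands.

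Since $U_k$ is unitary, $G(W_{U_k})$ has norm at most $\sqrt{2L+1}$ on $\mathcal X_n$. For a unit vector $Y$, successive conditioning gives $\mathbb E\exp(s\langle X',Y\rangle)\le\exp\big(s^2(2L+1)/(2D)\big)$. Hence
$$\mathbb P\big(\langle X',Y\rangle\ge\tfrac12\big)\le\exp\Big(-\frac D{8(2L+1)}\Big).$$

The group $U(n)$ has a $1/100$-net in operator norm of size $C^{n^2}$. So for small $\mathcal O$, the set $\Gamma_n(\mathcal O)$ is covered by $C^{n^2}K_{1/100}(n,\mathcal O)$ balls of radius $1/10$ centred at unit vectors. With probability tending to one, $X'$ is within $1/5$ of one of these centres. The union bound gives
$$h(A_N)\ge\frac{N^2}{8(2L+1)}-C.$$
This is at least $cN^2$ after increasing $N_0$.

### 7.2 The upper bound

We make [BV] quantitative, using the iterative covering method of [J2, HJK1].

Put $J_X\Delta=X^*\Delta+\Delta^*X$. As $\mathcal O$ shrinks, the singular value distribution of $J_X$ converges, uniformly over $X\in\Gamma_n(\mathcal O)$, to a probability measure $\nu$. This is the spectral measure of the absolute value of the free derivative of $v^tv-1$.

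We use two facts from [BV].

- By Lemmas 4.1 and 4.2 there, $\nu(\{0\})=N^{-2}$. Also $\nu$ is the law of $\sqrt{2+2t}$, where $t$ is the real part of the reversing operator.
- By Proposition 3.4 and the proofs of Theorem 3.5 and Lemma 3.6 there, the law of $t$ on $(-1,1)$ is $N^{-2}\sum_ic_i(1-t^2)^{-1}d\mu_i(t)$. There are at most $N^2$ terms, $c_i\le1/2$, and the even moments of $\mu_i$ are dominated by those of the semicircle law on $[-1,1]$.

The function $(1-t^2)^{-5/4}$ has nonnegative Taylor coefficients and is integrable for the semicircle law. Markov's inequality therefore gives
$$\nu([0,s])\le N^{-2}+C\sqrt s.\tag{7.1}$$

Fix a small $\varepsilon$, put $s=\varepsilon^{1/4}$, and take $\mathcal O$ small in terms of $\varepsilon$ and $N$. For $X\in\Gamma_n(\mathcal O)$, let $\mathcal T=\{i[z,X]:z=z^*\in M_n\}$ be the tangent space of its orbit.

Since $A_N$ is diffuse, the limiting singular value distribution of $z\mapsto[z,X]$ has no atom at $0$. That of $z\mapsto J_X(i[z,X])=i[z,X^*X-1]$ is $\delta_0$. So $\|J_X\Delta\|_2\le s\|\Delta\|_2$ on a subspace of $\mathcal T$ of dimension at least $(1-\varepsilon)n^2$.

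Let $\mathcal W\subset\mathcal T^\perp$ be spanned by the singular vectors of $J_X|_{\mathcal T^\perp}$ with singular value at most $s$. On the sum of $\mathcal W$ and the previous subspace, $J_X$ has norm at most $2s$. By (7.1), $\dim\mathcal W\le C\varepsilon^{1/8}D$.

Any microstate within $\varepsilon$ of the orbit of $X$ has a conjugate $X+\Delta$ nearest to $X$. It satisfies $\|\Delta\|_2\le\varepsilon$ and $\Delta\perp\mathcal T$. For small $\mathcal O$ we also have
$$\|J_X\Delta+\Delta^*\Delta\|_2\le\varepsilon^2,\qquad\|\Delta^*\Delta\|_2\le5.$$
Cut the spectrum of $\Delta^*\Delta$ at $\varepsilon$. This approximates $\Delta^*\Delta$ within $\varepsilon^{3/2}$ in $\|\cdot\|_2$ by a matrix $Z$ of rank at most $\varepsilon Nn$.

Record $Z$ and the projection of $\Delta$ onto $\mathcal W$, each to precision $\varepsilon^2$. The standard nets for balls and for low-rank matrices give at most $\exp\big(CD\varepsilon^{1/8}\log(1/\varepsilon)\big)$ records. Two matrices $\Delta$ with the same record differ by at most $C\varepsilon^{3/2}/s<\varepsilon^{9/8}$. Therefore
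$$h_{\varepsilon^{9/8}}\le h_\varepsilon+CN^2\varepsilon^{1/8}\log(1/\varepsilon).$$

For a small absolute constant $\varepsilon_1$, the volume bound gives $h_{\varepsilon_1}\le CN^2$. The increments are summable along $\varepsilon_{j+1}=\varepsilon_j^{9/8}$, so $h(A_N)\le CN^2$. This proves Theorem (B). ∎
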